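\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\w}{\omega}
\newcommand{\sbst}{\subseteq}
\newcommand{\as}{\subseteq^*}
\newcommand{\sm}{\setminus}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\MA}{\mathrm{MA}_{<\lambda}(\sigma\text{-linked})}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\dom}{\operatorname{dom}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}

\title[Sheaf amalgamations and P-points]{Sheaf amalgamations and models without P-points}
\author{Claude}
\date{Autonomous unpublished manuscript}

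\begin{document}

\begin{abstract}
By a classical theorem of Ketonen, P-points exist when $\fd=\fc$. Shelah proved that they need not exist, but his model and the later Silver models satisfy $\fd=\aleph_1$. We prove that there may be no P-points while the bounding and dominating numbers are arbitrarily large: For each regular $\lambda\ge\aleph_2$, a ccc forcing over a model of GCH produces a model with no P-points in which $\fp=\operatorname{add}(\mathcal N)=\fb=\fd=\lambda$. Martin's Axiom for $\sigma$-linked posets and fewer than $\lambda$ dense sets holds there.

The P-points are destroyed by a single generic real, and the main step is an amalgamation argument of Arhangel'ski\u{\i}'s $\alpha_1$ type. We give applications to ideal convergence, to Menger ultrafilters, and to Roitman's Model Hypothesis.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

All ultrafilters in this paper are nonprincipal ultrafilters on $\w$. A natural number is identified with the set of its predecessors, and \emph{almost all} means all but finitely many. We write $A\as B$ if $A\sm B$ is finite, and $A=^*B$ if $A\triangle B$ is finite.

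An ultrafilter $\cU$ is a \emph{P-point} if for all $A_0,A_1,\dots\in\cU$ there is $A\in\cU$ with $A\as A_k$ for all $k$. Rudin \cite{Rudin} constructed P-points from the Continuum Hypothesis, and Booth \cite{Booth} from Martin's Axiom. Let $\fb$ and $\fd$ be the least cardinalities of an unbounded and of a dominating subset of $\w^\w$, and let $\fc=2^{\aleph_0}$.\footnote{See \cite{Blass} for these and the other cardinal characteristics mentioned below.} Both constructions are covered by the following result.

\begin{thm}[Ketonen \cite{Ketonen}]\label{ketonen}
If $\fd=\fc$, then there is a P-point.
\end{thm}

Shelah proved that it is consistent that there are no P-points \cite{Wimmers,Shelah}. Chodounsk\'y and Guzm\'an \cite{CG} showed that there are none in the Silver models, and obtained models without P-points in which the continuum is arbitrarily large. These models are $\w^\w$-bounding extensions of models of the Continuum Hypothesis, and thus satisfy $\fd=\aleph_1$. To the best of our knowledge, it has been open whether $\fd>\aleph_1$, or even $\fp>\aleph_1$, implies that there is a P-point.

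This question is the first obstacle in the problem whether there always exists a P-point or a Q-point.\footnote{An ultrafilter is a \emph{Q-point} if for each partition of $\w$ into finite sets, it has an element meeting each piece in at most one point.} There are no Q-points in the Laver model \cite{Miller}, but $\fd=\aleph_1$ implies that Q-points exist \cite{Mathias}. Thus, a model with neither must satisfy $\aleph_1<\fd<\fc$.

The question may also be viewed as one about amalgamations. A topological space is an \emph{$\alpha_1$ space}, in the sense of Arhangel'ski\u{\i}, if countably many sequences converging to a point can always be merged into one sequence converging to that point, after finitely many terms are removed from each. For sets of reals $X$, Tsaban and Zdomskyy \cite{TZ} proved that $C_p(X)$ is an $\alpha_1$ space if, and only if, all Borel images of $X$ in $\w^\w$ are bounded. They also proved that this is equivalent to the $\cI$-convergence property of $X$ for a specific P-ideal $\cI$. In particular, all sets of cardinality smaller than $\fb$ have these properties. For a \emph{maximal} ideal $\cI$, the $\cI$-convergence property of a single point already says that the dual ultrafilter is a P-point (Section \ref{apps}). We show that no lower bound on $\fb$ provides this second kind of amalgamation.

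Let $\MA$ be the assertion that for each $\sigma$-linked poset and each family of fewer than $\lambda$ dense subsets of it, some filter meets all members of the family. It implies that $\fp$ and $\operatorname{add}(\mathcal N)$, and hence all cardinals in Cicho\'n's diagram, are at least $\lambda$.

\begin{thm}\label{main}
Assume GCH. Let $\lambda\ge\aleph_2$ be regular, and let $\mu>\lambda$ be a cardinal of cofinality at least $\lambda$. There is a ccc forcing extension in which:
\begin{enumerate}
\item There are no P-points.
\item $\MA$ holds.
\item $\fp=\operatorname{add}(\mathcal N)=\fb=\fd=\lambda$ and $\fc=\mu$.
\end{enumerate}
\end{thm}

The known proofs add many reals with countable supports, and such forcings collapse the continuum to $\aleph_1$. We destroy all P-points with \emph{one} real. We first embed $P(\lambda)$ into $P(\w)/\mathrm{fin}$. We then add, with finite conditions, a coherent sequence of $\lambda$ partial approximations to a subset of $\w$. Finally, we add a set $X$ that agrees with all the approximations, by a ccc forcing with the Sacks property. The traces of $X$ on the sets given by the embedding play the role of $\lambda^+$ Silver reals.

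Several ingredients have classical sources. Forcing an embedding of a Boolean algebra into $P(\w)/\mathrm{fin}$ is standard \cite{BFZ}. Our last forcing is a ccc suborder of a Grigorieff forcing \cite{Grigorieff}, in the tradition of Jensen's ccc posets of perfect trees \cite{Jensen,Velickovic}. The final contradiction follows the plan of Chodounsk\'y and Guzm\'an \cite{CG}: Use cumulative sums along the generic set, capture their limits by the Sacks property, and compare two coordinates with the same bounds. The preservation of $\MA$ is modeled on Roitman's argument for a random real \cite{Roitman}. The new point is the construction of approximations for which the last forcing is bounding, although the parameters coming from the embedding are all present from the start (Theorem \ref{finite}).

Apart from standard facts about forcing, the proof of Theorem \ref{main} is self-contained.

\section{A criterion for incompatible convergence}

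For each $k$, let $G_k=(\mathbb Z_2)^{2k+1}$, and let $G=\prod_kG_k$. Assign to each $n\in\w$ a \emph{row} $\rho(n)\in\w$ and a \emph{value} $\gamma(n)\in G_{\rho(n)}$, so that each pair $(k,g)$ with $g\in G_k$ is assigned to infinitely many $n$. Let $e_n\in G$ have $\gamma(n)$ in coordinate $\rho(n)$, and $0$ in all other coordinates. For $S\sbst\w$, define $\pi_S\colon\w\to G$ by
$$\pi_S(m)=\sum_{n\in S\cap m}e_n.$$
Then $\pi_S+\pi_{S'}=\pi_{S\triangle S'}$. For $\epsilon\in G$ and $f\in\w^\w$, let
$$\Conv(S,\epsilon,f)=\{m : \pi_S(m)(k)=\epsilon(k)\text{ for all }k\text{ with }f(k)\le m\}.$$
This set grows when $f$ is increased.

\begin{lem}\label{ppoint}
Let $\cU$ be a P-point. For each $S\sbst\w$, there are $\epsilon\in G$ and $f\in\w^\w$ such that $\Conv(S,\epsilon,f)\in\cU$.
\end{lem}
\begin{proof}
As $G_k$ is finite, there is $\epsilon(k)$ with $A_k=\{m:\pi_S(m)(k)=\epsilon(k)\}\in\cU$. Take $A\in\cU$ and $f$ such that $A\sm f(k)\sbst A_k$ for all $k$. Then $A\sbst\Conv(S,\epsilon,f)$.
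\end{proof}

\begin{lem}\label{criterion}
Let $S,S'\sbst\w$, $\epsilon,\epsilon'\in G$, and $f,g\in\w^\w$. Assume that $S\triangle S'=^*T\cup T'$, where:
\begin{enumerate}
\item $\rho$ is one-to-one on a cofinite subset of $T$, and $n\ge f(\rho(n))$ for almost all $n\in T$.
\item For each $k$ there is $n\in T\cap g(k)$ with $\rho(n)>k$ and $\gamma(n)\ne(\epsilon+\epsilon')(\rho(n))$.
\item $n\ge g(\rho(n))$ for almost all $n\in T'$.
\end{enumerate}
Then $\Conv(S,\epsilon,f)\cap\Conv(S',\epsilon',f)$ is finite.
\end{lem}
\begin{proof}
Only finitely many numbers are exceptions to the equality $S\triangle S'=T\cup T'$, to (1), or to (3). Let $k_0$ bound their rows. Fix $m\ge g(k_0)$, and let
$$k=\max\bigl(\{k_0\}\cup\rho[T'\cap m]\bigr).$$
By (3), $g(k)\le m$. Take $n$ as in (2), and let $l=\rho(n)$. As $l>k\ge k_0$, the number $n$ is the only element of $(S\triangle S')\cap m$ with row $l$. Therefore,
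$$\pi_S(m)(l)+\pi_{S'}(m)(l)=\gamma(n)\ne\epsilon(l)+\epsilon'(l).$$
As $f(l)\le n<m$, the number $m$ is not in both sets.
\end{proof}

\section{Coherent approximations}

Fix $\lambda$ and $\mu$ as in Theorem \ref{main}, in a model $V$ of GCH. Note that $\mu^{<\lambda}=\mu$.

\subsection{An embedding}
Consider the poset whose conditions consist of a finite set $F\sbst P(\lambda)$, a number $m$, and sets $u_W\sbst m$ for $W\in F$. A condition $(F',m',u')$ extends $(F,m,u)$ if $F\sbst F'$, $m\le m'$, $u'_W\cap m=u_W$ for all $W\in F$, and for each $n\in[m,m')$ there is $\alpha<\lambda$ such that
$$n\in u'_W\iff\alpha\in W\qquad(W\in F).$$
Two conditions with the same $m$ that agree on their common indices are compatible. By the $\Delta$-system lemma, the poset is ccc. Its cardinality is $\lambda^+$.

Let $V^*$ be obtained by forcing with this poset and then adding $\mu$ Cohen reals. In $V^*$ we have $\fc=\mu^{<\lambda}=\mu$, and we have generic sets $U_W\sbst\w$ for $W\in P(\lambda)\cap V$. By density, the map $W\mapsto U_W$ preserves the Boolean operations modulo finite sets. Moreover, if $W\ne\emptyset$, then each pair (row, value) is assigned to infinitely many elements of $U_W$.

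For $\xi<\lambda$, let $C_\xi=U_{\{\alpha:\alpha<\xi\}}$. Then $C_\xi\as C_\eta$ for $\xi<\eta$. Call a set $A\sbst\w$ \emph{large} if
$$\{n\in C_\xi:\rho(n)=k\}\as A$$
for all $\xi<\lambda$ and all $k$. Large sets are closed under finite intersections, and the notion is absolute between extensions of $V^*$.

\subsection{The forcing}
Work in $V^*$. We define posets $\bbP_\delta$, for $\delta\le\lambda$, by recursion. The lemmas below show, by the same recursion, that each $\bbP_\delta$ is ccc. Counting nice names then shows that $|\bbP_\delta|\le\mu$, and that $\bbP_\delta$ forces $2^{<\lambda}=\fc=\mu$.

For $\delta<\lambda$, let $\dot\bbR_\delta$ be a $\bbP_\delta$-name for the finite support product of all $\sigma$-linked posets whose underlying set is an ordinal smaller than $\lambda$. A finite support product of at most $\fc$ many $\sigma$-linked posets is $\sigma$-linked. Fix a name for a partition of $\dot\bbR_\delta$ into countably many linked pieces, enumerated by $\w$.

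A condition $p\in\bbP_\delta$ consists of the following.
\begin{itemize}
\item A finite set $F^p\sbst\delta$ and a \emph{length} $m^p\in\w$, such that $C_\xi\sm m^p\sbst C_\eta$ for all $\xi<\eta$ in $F^p$.
\item Functions $v^p_\xi\colon m^p\to\{0,1,*\}$ for $\xi\in F^p$. A number where the value is $*$ is a \emph{hole} of $v^p_\xi$.
\item A finite set $H^p$ of pairs $(\xi,\dot A)$, where $\xi\in F^p$ and $\dot A$ is a nice $\bbP_\xi$-name for a sequence $(\dot A_j)_{j\in\w}$ of large sets.
\item A finite partial function $r^p$ on $\delta$, where $r^p(\xi)$ is a nice $\bbP_\xi$-name for an element of $\dot\bbR_\xi$.
\end{itemize}
The restriction $p\rest\xi\in\bbP_\xi$ is obtained by discarding all data indexed by ordinals $\ge\xi$.

We let $q\le p$ if $F^p\sbst F^q$, $m^p\le m^q$, $H^p\sbst H^q$, $\dom r^p\sbst\dom r^q$, each $v^q_\xi$ with $\xi\in F^p$ extends $v^p_\xi$, $q\rest\xi\Vdash r^q(\xi)\le r^p(\xi)$ for all $\xi\in\dom r^p$, and the following hold for all $n\in[m^p,m^q)$ and all $\xi,\eta\in F^p$. Here $v$ stands for $v^q$.
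\begin{enumerate}
\item[(a)] If $v_\xi(n)=1$, then $n\in C_\xi$. If $v_\xi(n)=*$, then $n\notin C_\xi$.
\item[(b)] If $\xi<\eta$ and $v_\xi(n)\ne *$, then $v_\eta(n)=v_\xi(n)$.
\item[(c)] If $\eta=\xi+1$, $v_\xi(n)=*$ and $v_\eta(n)=1$, then $\rho(n)\ne\rho(n')$ for all $n'<n$ with $v_\xi(n')=*$ and $v_\eta(n')=1$.
\item[(d)] If $(\xi,\dot A)\in H^p$ and $v_\xi(n)=*$, then $q\rest\xi\Vdash n\in\dot A_j$, where $j$ is the last hole of $v_\xi$ below $n$ (and $j=0$ if there is none).
\end{enumerate}
By induction, $q\le p$ implies $q\rest\xi\le p\rest\xi$, and $\le$ is transitive.

We may always extend a condition by appending zeros to all functions $v_\xi$. In particular, we may add any ordinal $\xi$ to $F^p$: Let $v_\xi$ be identically $0$, and append zeros until the required inclusions hold. We may then add any pair $(\xi,\dot A)$ to $H^p$.

\begin{lem}[Lifting]\label{lift}
Let $\delta<\delta'\le\lambda$ and $p\in\bbP_{\delta'}$, and let $q\in\bbP_\delta$ extend $p\rest\delta$. Let $\sigma=\max(F^p\cap\delta)$, if it exists. Assume that either $u=\emptyset$, or else $\delta$ is a limit ordinal in $F^p$ and $u\sbst C_\delta\sm m^p$ is a set of holes of $v^q_\sigma$. Then there is $p'\le p$ in $\bbP_{\delta'}$ such that:
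\begin{enumerate}
\item $p'\rest\delta$ is obtained from $q$ by appending zeros.
\item The parts of $F$, $H$ and $r$ indexed by ordinals $\ge\delta$ are the same in $p$ and in $p'$.
\item For $\eta\in F^p\sm\delta$ and $n\in[m^p,m^{p'})$,
$$v^{p'}_\eta(n)=\begin{cases}1&\text{if } v^{p'}_\sigma(n)=1\text{ or }n\in u,\\0&\text{otherwise.}\end{cases}$$
\end{enumerate}
If $\sigma$ does not exist, then $u=\emptyset$ and the values in \textup{(3)} are $0$.
\end{lem}
\begin{proof}
Append zeros to $q$ until the inclusions required for $F^q\cup F^p$ hold, and define $p'$ by (1)--(3). The instances of (a)--(d) with all indices below $\delta$ hold because $q\le p\rest\delta$. We check the others.

Item (a) holds because $C_\sigma\sm m^p$ and $u$ are subsets of $C_\eta$. For (b), let $\xi\in F^p\cap\delta$. If $v_\xi(n)\in\{0,1\}$, then $v_\sigma(n)=v_\xi(n)$ and $n\notin u$, and thus $v_\eta(n)=v_\xi(n)$. All indices $\ge\delta$ receive the same value, which is not $*$. This gives the rest of (b), as well as (c) and (d) for $\xi\ge\delta$. The remaining case of (c) is $\xi=\sigma$ and $\eta=\delta=\sigma+1$. In this case $u=\emptyset$, and so $v_\sigma(n)=*$ implies $v_\delta(n)=0$.
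\end{proof}

It follows that $\bbP_\delta$ is a complete suborder of $\bbP_{\delta'}$.

\begin{lem}\label{ready}
Let $B=\{n\in C_\zeta:\rho(n)=k\}$, for some $\zeta$ and $k$. Each condition in $\bbP_\delta$ has an extension $q\in\bbP_\delta$ such that, for all $\xi$:
\begin{enumerate}
\item If $\xi\in\dom r^q$, then $q\rest\xi$ decides which linked piece contains $r^q(\xi)$.
\item If $(\xi,\dot A)\in H^q$ and $j$ is the last hole of $v^q_\xi$ (or $0$, if there is none), then there is $l$ such that $q\rest\xi\Vdash B\sm l\sbst\dot A_j$.
\end{enumerate}
\end{lem}
\begin{proof}
Given $p$, let $\xi$ be the largest ordinal for which one of the requirements fails. Extend $p\rest\xi$ in $\bbP_\xi$ to make the finitely many decisions required at $\xi$, and apply Lemma \ref{lift} with $u=\emptyset$. No requirements and no holes are added at ordinals $\ge\xi$. Thus, the largest ordinal where a requirement fails has decreased, and the process terminates.
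\end{proof}

\begin{lem}
$\bbP_\delta$ is ccc.
\end{lem}
\begin{proof}
Among $\aleph_1$ conditions satisfying Lemma \ref{ready}(1), there are, by the $\Delta$-system lemma, two conditions $p,p'$ of the same length that have the same functions $v_\xi$ at common indices, and decide the same linked piece at each $\xi\in\dom r^p\cap\dom r^{p'}$. Take the union of their data, and append zeros. At each $\xi\in\dom r^p\cap\dom r^{p'}$, use a name for a common extension of $r^p(\xi)$ and $r^{p'}(\xi)$, whenever one exists. By induction on $\xi$, the restriction of the resulting condition to $\xi$ extends both $p\rest\xi$ and $p'\rest\xi$.
\end{proof}

\subsection{The generic objects}
Fix a $\bbP_\lambda$-generic filter over $V^*$, and let $V_\delta$ be the extension of $V^*$ by its trace on $\bbP_\delta$. As $\bbP_\lambda=\bigcup_{\delta<\lambda}\bbP_\delta$ is ccc and $\lambda$ is regular, each bounded subset of $\lambda$ in $V_\lambda$ belongs to some $V_\delta$ with $\delta<\lambda$.

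The generic filter provides functions $v_\xi\colon\w\to\{0,1,*\}$, with $v_\xi\in V_{\xi+1}$. Let
$$X_\xi=v_\xi^{-1}(1),\qquad Y_\xi=v_\xi^{-1}(*),\qquad D_\xi=\w\sm Y_\xi,\qquad T_\xi=X_{\xi+1}\cap Y_\xi.$$
We think of $X_\xi$ as the trace on $D_\xi$ of a set that is yet to be added. For $n\in Y_\xi$, let $n^-$ be the preceding element of $Y_\xi$.

\begin{lem}\label{generic}
The following hold in $V_\lambda$.
\begin{enumerate}
\item $X_\xi\as C_\xi\as D_\xi$. If $\xi<\eta$, then $D_\xi\as D_\eta$ and $X_\eta\cap D_\xi=^*X_\xi$.
\item If $(A_j)_{j\in\w}\in V_\xi$ is a sequence of large sets, then $n\in A_{n^-}$ for almost all $n\in Y_\xi$.
\item $\rho$ is one-to-one on a cofinite subset of $T_\xi$. If $\varphi\in V_\xi$ and $\varphi(k)\subsetneq G_k$ for all $k$, then $\gamma(n)\notin\varphi(\rho(n))$ for infinitely many $n\in T_\xi$.
\item If $g\in\w^\w\cap V_\xi$, then $n\ge g(\rho(n))$ for almost all $n\in Y_\xi$, and $|Y_\xi\cap g(k)|\le k$ for almost all $k$.
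\item $\MA$.
\end{enumerate}
\end{lem}
\begin{proof}
Items (1) and (2), and the first assertion of (3), follow from (a)--(d) by density.

For the second assertion of (3), let $\dot\varphi$ be a $\bbP_\xi$-name, and let $p$ be a condition with $\xi,\xi+1\in F^p$. Take $k$ larger than the rows of all numbers below $m^p$. Extend $p\rest(\xi+1)$ to a condition $q\in\bbP_{\xi+1}$ that decides $\dot\varphi(k)$ and satisfies Lemma \ref{ready} for $B=\{n\in C_{\xi+1}:\rho(n)=k\}$. Let $p'\le p$ be given by Lemma \ref{lift}, with $u=\emptyset$. No $n\in[m^p,m^{p'})$ has $v_\xi(n)=*$ and $v_{\xi+1}(n)=1$.

Choose $n\in B\sm C_\xi$ with $\gamma(n)$ outside the decided set $\dot\varphi(k)$, such that $n$ is larger than $m^{p'}$ and than all numbers $l$ from Lemma \ref{ready}(2). This is possible since $C_{\xi+1}\sm C_\xi=^*U_{\{\xi\}}$. Append zeros to $p'$ up to $n$. At $n$, put $*$ at all indices $\le\xi$, and $1$ at all larger indices. Items (a) and (b) hold by the choice of $n$, item (c) by the choice of $k$, and item (d) by the choice of $q$. The resulting condition forces that $n\in T_\xi$ and $\gamma(n)\notin\dot\varphi(\rho(n))$.

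(4) We may assume that $g$ is increasing. The sets
$$A_j=\{n:n\ge g(j+1)\text{ and }n\ge g(\rho(n))\}$$
are large. Let $y_0<y_1<\cdots$ enumerate $Y_\xi$, which is infinite by (3). By (2), for almost all $k$ we have $y_k\ge g(\rho(y_k))$ and $y_k\ge g(y_{k-1}+1)\ge g(k)$.

(5) It suffices to consider $\sigma$-linked posets on ordinals smaller than $\lambda$. Such a poset, its partition into linked pieces, and fewer than $\lambda$ dense sets all belong to some $V_\xi$. The coordinates $r^p(\xi)$ provide a filter on $\bbR_\xi$ that is generic over $V_\xi$.
\end{proof}

\section{Amalgamation and the Sacks property}

Work in $V_\lambda$. Let $\bbQ$ consist of the pairs $(a,D)$ such that $a\sbst D\sbst\w$ and, for some $\xi<\lambda$,
$$D=^*D_\xi\quad\text{and}\quad a=^*X_\xi.$$
We call $\xi$ the \emph{level} of $(a,D)$. It is unique, since the sets $T_\xi$ are infinite. Let $(a',D')\le(a,D)$ if $D\sbst D'$ and $a'\cap D=a$.

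A condition $(a,D)$ of level $\xi$ has an extension of each level $\eta\ge\xi$, namely $(a\cup(X_\eta\sm D),D\cup D_\eta)$. As $\lambda\ge\aleph_2$, any $\aleph_1$ conditions have extensions of a common level. Each level is countable, and therefore $\bbQ$ is ccc and has cardinality $\lambda$. The generic object is a set $X\sbst\w$ such that $X\cap D=a$ for all $(a,D)$ in the generic filter. In particular,
\begin{equation}\label{trace}
X\cap D_\xi=^*X_\xi\qquad(\xi<\lambda).
\end{equation}

For $\delta<\lambda$, $m\in\w$ and $\tau\sbst m$, let
$$q(\delta,m,\tau)=\bigl(\tau\cup(X_\delta\sm m),\ m\cup D_\delta\bigr)\in\bbQ.$$
The following theorem is the main step of the proof.

\begin{thm}\label{finite}
For each maximal antichain $\cA\sbst\bbQ$, there is a closed unbounded set of ordinals $\delta<\lambda$ with the following property: For infinitely many $m$, each of the conditions $q(\delta,m,\tau)$, $\tau\sbst m$, extends an element of $\cA$.
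\end{thm}
\begin{proof}
We will arrange that $X_\delta$ meets $\cA$ without creating new holes. Since $X_\delta\as C_\delta$, we must first know that $\cA$ can be met using only elements of a single set $C_\eta$.

Call $Z\sbst P(\w)$ \emph{absorbing} if $Z$ is topologically closed, is closed under subsets, and for each $\xi<\lambda$ there is $k$ with $C_\xi\sm k\in Z$. Such a set is coded by its finite elements, and being absorbing is absolute between the models $V_\xi$ that contain the code. For $b\sbst\w$, let
$$Z/b=\{x\sbst\w:b\cup x\in Z\}.$$
Each sequence $(C_\xi\sm k)_{k\in\w}$ converges to $\emptyset$, and countably many of these sequences can be amalgamated inside a single one. The next proof is the usual use of the $\alpha_1$ property to diagonalize an iterated limit.

\begin{lem}\label{amalg}
If $Z$ is absorbing and $\xi<\lambda$, then $Z/(C_\xi\sm k)$ is absorbing for some $k$.
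\end{lem}
\begin{proof}
Otherwise, for each $k$ there is $\xi_k$ such that $(C_\xi\sm k)\cup(C_{\xi_k}\sm l)\notin Z$ for all $l$. Take $\eta$ above $\xi$ and all $\xi_k$, and $j$ with $C_\eta\sm j\in Z$. Choose $k$, and then $l$, such that $C_\xi\sm k$ and $C_{\xi_k}\sm l$ are subsets of $C_\eta\sm j$. Their union is in $Z$, a contradiction.
\end{proof}

\begin{lem}\label{absorb}
If $Z$ is absorbing and is coded in $V_\xi$, then $(C_\xi\cup Y_\xi)\sm k\in Z$ for some $k$.
\end{lem}
\begin{proof}
Take $k_0$ such that $Z'=Z/(C_\xi\sm k_0)$ is absorbing. Call a finite set $x$ \emph{safe} if $Z'/x$ is absorbing. The empty set is safe, and safe sets belong to $Z'$. If $x$ is safe and $\eta<\lambda$, then by Lemma \ref{amalg} for $Z'/x$, the set $x\cup\{n\}$ is safe for almost all $n\in C_\eta$. Thus, the sets
$$A_j=\{n:x\cup\{n\}\text{ is safe for each safe }x\sbst j+1\}$$
are large, and their sequence is in $V_\xi$. By Lemma \ref{generic}(2), there is $k\ge k_0$ such that $n\in A_{n^-}$ for all $n\in Y_\xi\sm k$. By induction, all finite initial segments of $Y_\xi\sm k$ are safe. As $Z'$ is closed, $Y_\xi\sm k\in Z'$.
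\end{proof}

The antichain $\cA$ is countable, and so the levels of its elements are bounded.

\begin{lem}\label{inside}
Let $\sigma<\lambda$ be above the levels of all elements of $\cA$, and let $a=^*X_\sigma$. There is $\eta<\lambda$ such that, for each $k$, there are a finite $u\sbst(C_\eta\cap Y_\sigma)\sm k$ and $(b,E)\in\cA$ with $(a\cup u)\cap E=b$.
\end{lem}
\begin{proof}
Call a finite set $u\sbst Y_\sigma$ \emph{good} if $(a\cup u)\cap E=b$ for some $(b,E)\in\cA$. Let $Z$ be the family of all sets with no good subset. If the lemma fails, then $Z$ is absorbing. Take $\xi>\sigma$ such that $Z$ is coded in $V_\xi$. By Lemma \ref{absorb}, there is $k$ such that
$$(C_\xi\cup Y_\xi)\sm k\in Z,\qquad X_\xi\sm k\sbst C_\xi,\qquad a\sbst D:=k\cup D_\sigma.$$
The condition $(a\cup(X_\xi\sm D),D\cup D_\xi)$ has a common extension $(c,D')$ with some $(b,E)\in\cA$. Then $c\cap D=a$ and $c\sm D\sbst(X_\xi\cup Y_\xi)\sm k$, and so $c\sm D\in Z$.

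Let $u=(c\cap E)\sm D$. This is a finite subset of $Y_\sigma$, since $E\as D_\sigma$. Moreover, $(a\cup u)\cap E=c\cap E=b$. Thus, $u$ is a good subset of $c\sm D$, a contradiction.
\end{proof}

Return to $V^*$, and let $\dot\cA$ be a name, forced to be a maximal antichain of $\bbQ$, whose value is $\cA$. As $\cA$ is coded by a real and $\bbP_\lambda$ is ccc, we may take $\dot\cA$ to be a $\bbP_{\sigma_0}$-name, where $\sigma_0<\lambda$ is forced to be above the levels of its elements. An ordinal $\eta$ as in Lemma \ref{inside} may be replaced by any larger one, and there are only countably many sets $a=^*X_\sigma$. Using the ccc again, for each $\sigma\ge\sigma_0$ there is $\eta(\sigma)<\lambda$ that is forced to work for all of them.

Let $\delta>\sigma_0$ be a limit ordinal such that $\eta(\sigma)<\delta$ for all $\sigma\in[\sigma_0,\delta)$. These ordinals form a closed unbounded set. We show that $\delta$ is as required.

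\begin{lem}\label{step}
Let $p\in\bbP_\lambda$, $\delta\in F^p$, and $\tau\sbst m^p$. There is $p'\le p$ such that $v^{p'}_\delta$ has no holes in $[m^p,m^{p'})$, and $p'$ forces that $q(\delta,m^p,\tau)$ extends an element of $\dot\cA$.
\end{lem}
\begin{proof}
Choose $\sigma\in[\sigma_0,\delta)$ above $F^p\cap\delta$. Add $\sigma$ to $F^p$ and append zeros, to obtain a condition $p_1$ whose length $m_1$ satisfies $C_{\eta(\sigma)}\sm m_1\sbst C_\delta$. Let $\dot a$ name the set $\tau\cup(X_\sigma\sm m_1)$.

By Lemma \ref{inside}, in a generic extension by a filter containing $p_1$, there are $l\in\w$ and a set $u\sbst C_\delta\cap[m_1,l)$ such that:
\begin{itemize}
\item[$(\dagger)$] $u\sbst Y_\sigma$, and some $(b,E)\in\dot\cA$ satisfies $(\dot a\cup u)\cap E=b$ and $E\sbst l\cup D_\sigma$.
\end{itemize}
This statement concerns only objects of $V_\delta$. Therefore, for some $u$ and $l$ it is forced by a condition $q\le p_1\rest\delta$ in $\bbP_\delta$, of length at least $l$. The elements of $u$ are holes of $v^q_\sigma$. Apply Lemma \ref{lift} to $p_1$, $q$ and $u$, to obtain a condition $p'$, of length $m'\ge l$. It adds no holes to $v_\delta$.

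Consider a generic filter containing $p'$, and let $(b,E)$ be as in $(\dagger)$. We have $[m^p,m')\sbst D_\delta$ and, by (b), $D_\sigma\sm m'\sbst D_\delta$. Hence,
$$E\sbst m'\cup D_\sigma\sbst m^p\cup D_\delta.$$
The sets $\tau\cup(X_\delta\sm m^p)$ and $a\cup u$ agree on $m'\cup D_\sigma$. Indeed, both are equal to $\tau$ below $m_1$, they agree on $[m_1,m')$ by Lemma \ref{lift}(3), and they agree on $D_\sigma\sm m'$ by (b). Thus, $q(\delta,m^p,\tau)\le(b,E)$.
\end{proof}

Let $p$ be any condition with $\delta\in F^p$, and let $m=m^p$. We treat the finitely many sets $\tau\sbst m$ one after another. Assume that we have reached a condition $p'\le p$ such that $v^{p'}_\delta$ has no holes in $[m,m^{p'})$. For the next set $\tau$, let
$$\tau'=\tau\cup\{n\in[m,m^{p'}):v^{p'}_\delta(n)=1\}.$$
Then $p'$ forces that $q(\delta,m^{p'},\tau')=q(\delta,m,\tau)$, and we apply Lemma \ref{step} to $p'$ and $\tau'$. The final condition forces that all conditions $q(\delta,m,\tau)$ extend elements of $\dot\cA$. As we may begin with an arbitrarily long extension of any given condition, Theorem \ref{finite} follows by density.
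\end{proof}

For $q=(a,D)\in\bbQ$, let $K_q=\{x\sbst\w:x\cap D=a\}$, a compact subset of $P(\w)$. For $x\in K_q$ and $m\in\w$, the pair $q[x,m]=(a\cup(x\cap m),D\cup m)$ is an extension of $q$.

\begin{cor}\label{reading}
Given fewer than $\lambda$ many $\bbQ$-names for ordinals, the conditions $q$ with the following property are dense: For each of the given names there is $m$ such that all conditions $q[x,m]$, $x\in K_q$, decide that name.
\end{cor}
\begin{proof}
For each name, fix a maximal antichain of conditions deciding it. The intersection of the corresponding closed unbounded sets is unbounded. Let $q$ be any condition whose level $\delta$ lies in this intersection. For all sufficiently large $m$, we have $q[x,m]=q(\delta,m,x\cap m)$ for all $x\in K_q$.
\end{proof}

\begin{cor}[Sacks property]\label{sacks}
For each $h\in\w^\w\cap V_\lambda[X]$, there is $\varphi\in V_\lambda$ such that $h(k)\in\varphi(k)$ and $|\varphi(k)|\le2^k$ for all $k$.
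\end{cor}
\begin{proof}
Apply Corollary \ref{reading} to the names $\dot h(k)$, below a given condition. We obtain $q$ and an increasing $g\in\w^\w$ such that $q[x,g(k)]$ decides $\dot h(k)$, for all $x\in K_q$ and all $k$. Take $\xi$ above the level of $q$, with $g\in V_\xi$. By Lemma \ref{generic}(4), there is $k_0$ such that $|Y_\xi\cap g(k)|\le k$ for all $k\ge k_0$. Extend $q$ to a condition $q'=(a',D')$ with $g(k_0)\cup D_\xi\sbst D'$. For each $k$, there are at most $2^k$ sets $x\cap g(k)$ with $x\in K_{q'}$. Let $\varphi(k)$ consist of the corresponding values of $\dot h(k)$.
\end{proof}

\section{A model without P-points}

We prove that $V_\lambda[X]$, which is a ccc extension of $V$, is as required in Theorem \ref{main}.

\begin{thm}\label{none}
There are no P-points in $V_\lambda[X]$.
\end{thm}
\begin{proof}
Assume that $\cU$ is a P-point. For each set $W\in V$ of even ordinals below $\lambda$, let $S_W=X\cap U_W$. By Lemma \ref{ppoint}, there are $\epsilon_W$ and $f_W$ such that $\Conv(S_W,\epsilon_W,f_W)\in\cU$. By Corollary \ref{sacks}, we may increase $f_W$ so that it belongs to $V_\lambda$, and we may find $\varphi_W\in V_\lambda$ such that
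$$\epsilon_W(k)\in\varphi_W(k)\sbst G_k\quad\text{and}\quad|\varphi_W(k)|\le2^k$$
for all $k$. Choose $\zeta_W<\lambda$ with $f_W,\varphi_W\in V_{\zeta_W}$.

There are $\lambda^+$ sets $W$, and only $\lambda$ bounded subsets of $\lambda$ in $V$. Thus, there are distinct $W$ and $W'$ with $\zeta_W=\zeta_{W'}=\zeta$ and $W\cap\zeta=W'\cap\zeta$. Let $\xi=\min(W\triangle W')$. Then $\xi\ge\zeta$, and all other elements of $W\triangle W'$ are at least $\xi+2$. We have
$$S_W\triangle S_{W'}=^*(X\cap U_{\{\xi\}})\cup T',\quad\text{where }T'=X\cap U_{(W\triangle W')\sm\{\xi\}}.$$
By \eqref{trace} and Lemma \ref{generic}(1),
$$X\cap U_{\{\xi\}}=^*X_{\xi+1}\sm C_\xi=^*T_\xi\quad\text{and}\quad T'\as X\sm C_{\xi+2}\as Y_{\xi+2}.$$

Let $f=\max(f_W,f_{W'})$ and $\varphi(k)=\varphi_W(k)+\varphi_{W'}(k)$. Both belong to $V_\xi$, and $|\varphi(k)|\le4^k<|G_k|$. We verify the assumptions of Lemma \ref{criterion}, with $T=T_\xi$.

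As $T_\xi\sbst Y_\xi$, assumption (1) follows from items (3) and (4) of Lemma \ref{generic}. By item (3) there, for each $k$ there is $n\in T_\xi$ with $\rho(n)>k$ and $\gamma(n)\notin\varphi(\rho(n))$. Let $g(k)$ be the successor of the least such $n$. Since $(\epsilon_W+\epsilon_{W'})(l)\in\varphi(l)$ for all $l$, assumption (2) holds. Finally, $g\in V_{\xi+2}$ and $T'\as Y_{\xi+2}$, and so assumption (3) follows from Lemma \ref{generic}(4).

By Lemma \ref{criterion}, the elements $\Conv(S_W,\epsilon_W,f)$ and $\Conv(S_{W'},\epsilon_{W'},f)$ of $\cU$ have finite intersection, a contradiction.
\end{proof}

\begin{thm}\label{ma}
$\MA$ holds in $V_\lambda[X]$.
\end{thm}
\begin{proof}
Let a $\sigma$-linked poset and $\theta<\lambda$ dense sets be given, with $\theta$ infinite. Passing to a suitable suborder and enumerating it, we may assume that we have a preorder $\preceq$ on $\theta$, together with functions $\ell\colon\theta\to\w$, $w\colon\theta^2\to\theta$, and $d_i\colon\theta\to\theta$ for $i<\theta$, such that:
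\begin{itemize}
\item If $\ell(\alpha)=\ell(\beta)$, then $w(\alpha,\beta)\preceq\alpha$ and $w(\alpha,\beta)\preceq\beta$.
\item $d_i(\alpha)\preceq\alpha$, and $d_i(\alpha)$ is in the $i$th dense set.
\end{itemize}
We need a directed set meeting the range of each $d_i$.

Work in $V_\lambda$, below a condition forcing the above. Apply Corollary \ref{reading} to the names for all values of these functions and for the truth values of all statements $\alpha\preceq\beta$, to obtain a condition $q$. For each $x\in K_q$, the decisions made by the conditions $q[x,m]$ define $\preceq^x$, $\ell^x$, $w^x$ and $d_i^x$. Each value depends on $x$ in a locally constant way. Any finitely many of these values are forced by a single extension of $q$. Therefore, $\preceq^x$ is a preorder, and the displayed inequalities hold for it.

Let $\mathbb S$ be the set of all locally constant functions $h\colon K_q\to\theta$, where $h\le h'$ if $h(x)\preceq^xh'(x)$ for all $x\in K_q$. Assign to $h$ the locally constant function $x\mapsto\ell^x(h(x))$. As $K_q$ is compact and metrizable, only countably many functions are assigned. If $h$ and $h'$ are assigned the same function, then $x\mapsto w^x(h(x),h'(x))$ extends both. Thus, $\mathbb S$ is $\sigma$-linked.

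For each $i$, the functions $x\mapsto d^x_i(h(x))$, $h\in\mathbb S$, form a dense subset of $\mathbb S$. By Lemma \ref{generic}(5), some filter $\mathcal F\in V_\lambda$ meets all these sets. A locally constant function on $K_q$ depends only on a fixed initial segment of its argument, and so it can be evaluated at $X$. The condition $q$ forces that $\{h(X):h\in\mathcal F\}$ is directed and meets the range of each $d_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Items (1) and (2) are Theorems \ref{none} and \ref{ma}. By Lemma \ref{generic}(4), the increasing enumeration of $Y_\xi$ dominates $\w^\w\cap V_\xi$. By Corollary \ref{sacks}, these $\lambda$ enumerations form a dominating family in $V_\lambda[X]$. Thus, $\fd\le\lambda$. By (2), the cardinals $\fp$ and $\operatorname{add}(\mathcal N)$ are at least $\lambda$, and both are at most $\fb\le\fd$. Finally, $\fc=\mu$ in $V_\lambda$, and $\bbQ$ is a ccc poset of cardinality $\lambda$.
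\end{proof}

\section{Applications}\label{apps}

Throughout this section, $\lambda$ is as in Theorem \ref{main}, and \emph{the model} is the one constructed there.

\subsection{Ideal convergence}
Let $\cI$ be a proper ideal on $\w$ containing the finite sets. A sequence of reals $r_n$ \emph{$\cI$-converges} to $0$ if $\{n:|r_n|\ge\varepsilon\}\in\cI$ for each $\varepsilon>0$. Following Jasinski and Rec\l{}aw \cite{JR}, a space has the \emph{$\cI$-convergence property} if each sequence of continuous real-valued functions on it that $\cI$-converges to $0$ at each point converges pointwise to $0$ along a set whose complement is in $\cI$.

\begin{cor}
In the model, $C_p(Y)$ is an $\alpha_1$ space for each set $Y$ of fewer than $\lambda$ irrational numbers, but no nonempty space has the $\cI$-convergence property for a maximal ideal $\cI$.
\end{cor}
\begin{proof}
As $|Y|<\fb$, all Borel images of $Y$ in $\w^\w$ are bounded, and so $C_p(Y)$ is an $\alpha_1$ space \cite{TZ}.

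Assume that a nonempty space has the $\cI$-convergence property, and let $A_0,A_1,\dots\in\cI$. Let $r_n=1/(k+1)$ for the least $k$ with $n\in A_k$, and $r_n=0$ if there is no such $k$. The constant functions $r_n$ $\cI$-converge to $0$. A set along which they converge has finite intersection with each $A_k$. Thus, if $\cI$ is maximal, then its dual is a P-point.
\end{proof}

\subsection{Menger ultrafilters and function spaces}
A space is \emph{Menger} if from each sequence of open covers one can select finite subfamilies whose union is a cover. We view an ultrafilter $\cU$ as a subspace of $P(\w)$. Marciszewski \cite{Marciszewski} proved that, for the subspace $\w\cup\{\cU\}$ of $\beta\w$, the space $C_p(\w\cup\{\cU\})$ is hereditarily Baire if, and only if, $\cU$ is a P-point.

\begin{cor}
In the model, no ultrafilter is Menger, and no space $C_p(\w\cup\{\cU\})$ is hereditarily Baire.
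\end{cor}
\begin{proof}
We recall the standard proof that a Menger ultrafilter $\cU$ is a P-point. Let $A_0\supseteq A_1\supseteq\cdots$ be in $\cU$. For each $k$, the open sets $\{x:n\in x\}$, $n\in A_k$, cover $\cU$. Thus, there are finite sets $F_k\sbst A_k$ such that $A=\bigcup_kF_k$ meets all elements of $\cU$. Then $A\in\cU$, and $A\as A_k$ for all $k$.
\end{proof}

\subsection{The Model Hypothesis}
Roitman's \emph{Model Hypothesis} asserts that $H(\aleph_1)$ is an increasing union of elementary submodels, none of which contains a dominating family. Barriga-Acosta, Brian and Dow \cite{BBD} proved that it implies the existence of P-points.

\begin{cor}
The Model Hypothesis fails in the model. In particular, it can be made to fail by a ccc forcing, and it does not follow from $\fp=\fd>\aleph_1$.\qed
\end{cor}

\section{Back to Ketonen's theorem}

The assumptions on $\mu$ in Theorem \ref{main} cannot be weakened. If $\MA$ holds, then $2^{<\lambda}=\fc$, and so the cofinality of $\fc$ is at least $\lambda$. If in addition $\fc=\lambda$, then $\fd=\fc$ and there is a P-point by Theorem \ref{ketonen}. Thus, $\MA$ together with the values $\fd=\lambda$ and $\fc=\mu$ yields a P-point exactly in the case covered by Ketonen. In particular, the model with
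$$\fp=\fd=\aleph_2\quad\text{and}\quad\fc=\aleph_3$$
has the smallest continuum possible for a model with $\fd>\aleph_1$ and no P-points.

Our models satisfy $\operatorname{cov}(\mathcal M)=\fd$, and therefore contain Q-points \cite{Canjar}. So we do not settle whether there always exists a P-point or a Q-point. We only show that the inequalities $\aleph_1<\fd<\fc$, which a counterexample must satisfy, do not force the existence of a P-point. The proof of Theorem \ref{ma} uses $\sigma$-linkedness in an essential way, and we leave the following open.

\begin{prob}
Does the full Martin's Axiom for $\aleph_1$ dense sets imply that there is a P-point?
\end{prob}

\begin{thebibliography}{99}

\bibitem{BBD} H. Barriga-Acosta, W. Brian, A. Dow, \emph{On Roitman's principles $\mathsf{MH}$ and $\Delta$}, arXiv:2309.10307.

\bibitem{BFZ} J. Baumgartner, R. Frankiewicz, P. Zbierski, \emph{Embedding of Boolean algebras in $P(\w)/\mathrm{fin}$}, Fund. Math. \textbf{136} (1990), 187--192.

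\bibitem{Blass} A. Blass, \emph{Combinatorial cardinal characteristics of the continuum}, in: Handbook of Set Theory, Springer, 2010, 395--489.

\bibitem{Booth} D. Booth, \emph{Ultrafilters on a countable set}, Ann. Math. Logic \textbf{2} (1970), 1--24.

\bibitem{Canjar} R. M. Canjar, \emph{On the generic existence of special ultrafilters}, Proc. Amer. Math. Soc. \textbf{110} (1990), 233--241.

\bibitem{CG} D. Chodounsk\'y, O. Guzm\'an, \emph{There are no P-points in Silver extensions}, Israel J. Math. \textbf{232} (2019), 759--773.

\bibitem{Grigorieff} S. Grigorieff, \emph{Combinatorics on ideals and forcing}, Ann. Math. Logic \textbf{3} (1971), 363--394.

\bibitem{JR} J. Jasinski, I. Rec\l{}aw, \emph{Ideal convergence of continuous functions}, Topology Appl. \textbf{153} (2006), 3511--3518.

\bibitem{Jensen} R. Jensen, \emph{Definable sets of minimal degree}, in: Mathematical Logic and Foundations of Set Theory, North-Holland, 1970, 122--128.

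\bibitem{Ketonen} J. Ketonen, \emph{On the existence of P-points in the Stone--\v{C}ech compactification of integers}, Fund. Math. \textbf{92} (1976), 91--94.

\bibitem{Marciszewski} W. Marciszewski, \emph{P-filters and hereditary Baire function spaces}, Topology Appl. \textbf{89} (1998), 241--247.

\bibitem{Mathias} A. R. D. Mathias, \emph{$0^\#$ and the p-point problem}, in: Higher Set Theory, Lecture Notes in Math. 669, Springer, 1978, 375--384.

\bibitem{Miller} A. W. Miller, \emph{There are no Q-points in Laver's model for the Borel conjecture}, Proc. Amer. Math. Soc. \textbf{78} (1980), 103--106.

\bibitem{Roitman} J. Roitman, \emph{Adding a random or a Cohen real: topological consequences and the effect on Martin's axiom}, Fund. Math. \textbf{103} (1979), 47--60; correction, \textbf{129} (1988), 141.

\bibitem{Rudin} W. Rudin, \emph{Homogeneity problems in the theory of \v{C}ech compactifications}, Duke Math. J. \textbf{23} (1956), 409--419.

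\bibitem{Shelah} S. Shelah, \emph{Proper and Improper Forcing}, second edition, Springer, 1998.

\bibitem{TZ} B. Tsaban, L. Zdomskyy, \emph{Hereditarily Hurewicz spaces and Arhangel'ski\u{\i} sheaf amalgamations}, J. Eur. Math. Soc. \textbf{14} (2012), 353--372.

\bibitem{Velickovic} B. Veli\v{c}kovi\'c, \emph{CCC posets of perfect trees}, Compositio Math. \textbf{79} (1991), 279--294.

\bibitem{Wimmers} E. L. Wimmers, \emph{The Shelah P-point independence theorem}, Israel J. Math. \textbf{43} (1982), 28--48.

\end{thebibliography}

\end{document}
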